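\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\lessapprox}
\newcommand{\ls}{\lesssim}
\newcommand{\tp}{\tilde\psi}
\newcommand{\tF}{\tilde F}
\newcommand{\tw}{\tilde w}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Helical travelling waves in a circular pipe}
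\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hagen--Poiseuille flow is linearly stable at large Reynolds number. Smith and Bodonyi (1982) predicted by formal asymptotics that a circular pipe nevertheless carries helical waves with a nonlinear critical layer. We prove that such waves exist, with long wavelength, at every sufficiently large Reynolds number. They solve the three-dimensional Navier--Stokes equations with the no-slip condition and a constant mean pressure gradient, and they transport less fluid than the laminar flow. In particular, the laminar flow is not globally stable. The proof uses the Prandtl--Batchelor method in the frame of the wave.
\end{abstract}
\maketitle

\section{Introduction}

In 1883 Reynolds \cite{R} observed that fast flow through a straight circular pipe does not stay laminar unless it is carefully protected from disturbances. Linear theory does not account for this. The laminar flow is believed to be linearly stable at every Reynolds number, and Chen, Wei and Zhang \cite{CWZ} proved that it is so at large Reynolds number. The present picture of transition is based instead on travelling waves of finite amplitude, which were computed by Faisst and Eckhardt \cite{FE} and by Wedin and Kerswell \cite{WK}.

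To our knowledge, the existence of a nontrivial travelling wave in a pipe has not been proved at any Reynolds number. Nor do we know of a proof that some axially periodic solution fails to return to the laminar state. Bifurcation theory \cite{JS} produces waves from a neutral mode of the viscous linearized problem, and no such mode is available here.

In this paper we construct travelling waves at all large Reynolds numbers. Let $B_r\subset\mathbb R^2$ be the disk of radius $r$. In $B_1\times\mathbb R$ we consider
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\p_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla\mathsf p-\nu\Delta\mathbf u=4\nu\,\mathbf e_z,\\
&\nabla\cdot\mathbf u=0,\qquad \mathbf u|_{r=1}=0,
\end{aligned}\right.
\end{equation}
with $\mathbf u$ and $\mathsf p$ periodic in $z$. The right-hand side is the imposed pressure gradient, $1/\nu$ is the Reynolds number, and the laminar solution is $(1-r^2)\mathbf e_z$.

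The structure of our waves was discovered by Smith and Bodonyi \cite{SB}. They used the formal theory of nonlinear critical layers due to Benney and Bergeron \cite{BB}, Davis \cite{Da} and Haberman \cite{Ha}. In their picture a helical mode of azimuthal wavenumber one opens a cat's eye at the radius where the fluid moves with the wave, and the amplitude is fixed by a balance between this layer and the wall layer. Deguchi and Walton \cite{DW} later found such waves numerically. Among related rigorous results, Lin and Zeng \cite{LZ} constructed inviscid cat's eyes near plane Couette flow, and Wang and Xie \cite{WX} proved structural stability of the laminar pipe flow within steady axisymmetric flows.

Our method comes from the work of Fei, Gao, Lin and Tao \cite{FGLT} on steady plane flows in a disk with a moving wall. There the interior flow is selected by viscosity along closed streamlines \cite{B}, and its free constant is determined by a periodic boundary layer \cite{W}. Their linear estimate has two halves: convection controls the variation along streamlines, and viscosity controls the averages over them. Further results on Prandtl--Batchelor flows can be found in \cite{CFLZ,DIN,FGLT2,GXX,JT}. We use the fact that a helical wave, seen in its own frame, is also a steady flow in a disk with a moving wall. The new difficulties are a separatrix whose position is unknown, and a centrifugal coupling between the axial velocity and the vorticity.

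To state the result, put
\begin{equation}\label{In}
\beta_n=\frac{\sqrt{n^2+4}-n}{2},\qquad
I_n(\zeta)=\re\int_0^1t^{n+\beta_n-1}(1-t)^{-\beta_n}(1-\zeta t)^{\beta_n}\,dt .
\end{equation}
We shall see that $I_1$ has exactly one positive zero $1/s_*$, and that $s_*<1$. Let $c_*=1-s_*$; numerically, $c_*\approx0.28$. Let $\phi_*(r)$ be the multiple of $rI_1(r^2/s_*)$ with $\pi\int_0^1\phi_*r^2dr=1$.

\begin{theorem}\label{main}
There are positive constants $\ka_0,N,A_*,C_*,C$ with the following property. If
\[
0<\ka<\ka_0,\qquad 0<\alpha\le\ka^N,\qquad \nu=\alpha\ka,
\]
then \eqref{NS} has a smooth solution whose pressure and cylindrical components $u^r,u^\theta,u^z$ depend only on $r$ and $\theta-\alpha(z-ct)$. It satisfies
\[
\|u^z-(1-r^2)\|_{L^\infty}+\alpha^{-1}\|(u^r,u^\theta)\|_{L^\infty}\le C\ka^{1/6}.
\]
Moreover, as $\ka\to0$, uniformly in $\alpha$, we have $c\to c_*$ and
\begin{gather*}
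\int_{B_1}u^z\,dx=\frac\pi2-(C_*+o(1))\ka^{1/6},\\
ru^r=\alpha\ka^{1/3}\big(A_*\phi_*(r)\sin(\theta-\alpha(z-ct))+o(1)\big)\quad\text{locally uniformly in }r<1.
\end{gather*}
\end{theorem}

Taking $\ka=\nu^{1/(N+1)}$, we obtain the following consequence.

\begin{corollary}
There is $\beta>0$ such that, for every sufficiently small $\nu$, \eqref{NS} has an axially periodic solution whose $L^\infty$ distance from the laminar flow is positive, independent of time, and at most $C\nu^\beta$.
\end{corollary}

\begin{remark}
The period $2\pi/\alpha$ tends to infinity with the Reynolds number. Waves with $\alpha$ of order one are also predicted in \cite{SB}, and we do not construct them. We make no claim about the stability or uniqueness of our waves.
\end{remark}

We now outline the proof. Put $\de=\ka^{1/6}$.

{\bf Step 1: Approximate solutions.} The problem reduces to a system in the disk for a stream function $\psi$, the axial velocity $w$ and a vorticity $Z$. We take $\psi$ close to the laminar stream function plus $A\de^2\phi_*\cos\theta$, so that there is a cat's eye of width $\de$. The Prandtl--Batchelor principle then gives approximations of $w$ and $Z$. They are built on the exact streamlines of $\psi$, because the viscous layer along the separatrix is thinner than the uncertainty in its position.

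{\bf Step 2: Linear stability.} For the advection--diffusion operator $\cL$ of $\psi$ we prove
\[
\|v\|_{L^\infty}\le|\log\de|^C\big(\de^{-1}\|\cL v\|_{L^\infty}+\|\Pi v\|_{L^\infty}\big),
\]
where $\Pi v$ is determined by the viscous flux of $v$ through the streamlines. This is the counterpart of the two estimates of \cite{FGLT}. The centrifugal term is too large to be treated as a source, and we remove it by a commutator identity. An averaging lemma then recovers enough regularity in $\theta$ to preserve the shape of the eye.

{\bf Step 3: Selection of speed and amplitude.} We add a periodic boundary layer at the wall and apply Schauder's theorem. Two scalar conditions remain. The first selects $c$. The second says that the wall exerts no torque, and it plays the role of the Batchelor--Wood formula. The wall layer contributes a positive multiple of $A^2\de$ to the mean wall vorticity, and the eye a negative multiple of $\sqrt A\,\de$. This selects $A>0$.

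Section 2 contains the approximate solutions and Section 3 the linear estimates. In Section 4 we estimate the errors and obtain the fixed point. Theorem \ref{main} is proved in Section 5. Two computations are left to the Appendix.

\section{Construction of approximate solutions}

We write $s=r^2$, $E=s\p_s=\frac12x\cdot\nabla$ and $x^\perp=(-x_2,x_1)$, and
\[
\{f,g\}=\nabla^\perp f\cdot\nabla g=2(f_sg_\theta-f_\theta g_s).
\]
A bar denotes the mean in $\theta$, and $f_{\neq}=f-\bar f$. An unmarked norm $\|\cdot\|$ is a supremum norm. The cutoff $\chi$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We use the scales
\[
\de=\ka^{1/6},\quad \ell=\log\tfrac1\de,\quad h=\de^{5/2},\quad \eta=\tfrac1{200},\quad
\de_1=\de^{1-\eta},\quad \de_2=\de^{2.05},\quad y_1=\de^{1/4}.
\]
Thus $\ka=\de h^2$. We always take $\de$ small. The notations $a\ls b$ and $a\la b$ mean $a\le Cb$ and $a\le\ell^Cb$, with $C$ independent of $\de$. A quantity is \emph{polynomially bounded} if it is at most $\de^{-C}$.

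\subsection{Helical equations}

For functions $\psi,w$ on $B_1$ put
\[
\cL=\{\psi,\cdot\}-\ka\Delta,\qquad S=w^2-4\psi .
\]
Appendix A shows that a solution of
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\cL w=4\ka+\alpha^2\mathcal F_1(\psi,w),\\
&\cL Z=-S_\theta+\alpha^2\mathcal F_2(\psi,w),\\
&\Delta\psi=Z-2w+2s,\\
&\psi_\theta=0,\quad \psi_r=-w=c\quad\text{on }r=1,
\end{aligned}\right.
\end{equation}
with $c$ constant, gives a helical wave of speed $c$. On the section $z=ct$ its velocity is
\begin{equation}\label{vel}
\mathbf u=\alpha(\nabla^\perp\psi+wx^\perp)+(w+c)\mathbf e_z .
\end{equation}
Here $\mathcal F_1$ is a polynomial in $x,\ka,\alpha$, the derivatives of $\psi$ up to order three and those of $w$ up to order two. The polynomial $\mathcal F_2$ contains one more derivative of each.

Given $s_c\in(0,1)$, let $y=s-s_c$ and $c_0=1-s_c$. The laminar flow, in the frame of speed $c_0$, is
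\[
\psi=\Psi:=y^2/4,\qquad w=W:=-y,\qquad Z=S=0 .
\]
We write $\tp=\psi-\Psi$ and $\tw=w-W$.

\subsection{The linearized Euler equation and its solvability}

For $\alpha=\ka=0$, the nonzero modes of the linearized system satisfy $\tw=-2\tp/y$ and $Z=0$. Hence $\Delta\tp=4\tp/y$. We interpret $1/y$ as the principal value $\p_s\log|y|$, and approximate the potential by
\[
q=\frac4y\big(1-\chi(\Psi/y_1^2)\big).
\]
Let $\mathcal H=\{u\in H^1_0(B_1):\bar u=0\}$. For $L$ supported near the circle $y=0$ we have
\[
\Big|\int L_s\,uv\,dx\Big|\ls\|L\|_{L^4}\|u\|_{H^1}\|v\|_{H^1}.
\]
Since $q$ is odd in $y$, it has a primitive that equals $4\log|y|$ for $|y|\ge3y_1$ and converges to $4\log|y|$ in $L^4$. Therefore $q\to4/y$ in the norm of operators $\mathcal H\to\mathcal H^*$. The limit is compact and depends continuously on $s_c$.

\begin{lemma}\label{kernel}
The function $I_1$ is strictly decreasing on $(0,\infty)$ and has a zero $1/s_*>1$. For $s_c=s_*$, the kernel of $\Delta-4/y$ in $\mathcal H$ is spanned by $\phi_*\cos\theta$ and $\phi_*\sin\theta$. Also $\phi_*>0$ on $(0,1)$ and $\phi_*'(1)<0$.
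\end{lemma}

\begin{proof}
The mode $n\ge1$ solves $4(s\phi_s)_s-n^2\phi/s=4\phi\,\p_s\log|y|$. Near $y=0$ this is a first order system for $\phi$ and $s\phi_s-\phi\log|y|$ with integrable coefficients. So solutions continue uniquely across $y=0$, with these two quantities continuous.

For $s<s_c$, the solution regular at the origin is
\[
r^n\,{}_2F_1(n+\beta_n,-\beta_n;n+1;s/s_c).
\]
Near $y=0$ it has the form $a(1+s_c^{-1}y\log(-y))+by+O(y^2\log|y|)$, with $a,b$ real. Its continuation is therefore the real part of its analytic continuation. By Euler's integral, it is a multiple of $r^nI_n(s/s_c)$.

For $\zeta t>1$ we have $\re(1-\zeta t)^{\beta_n}=\cos(\pi\beta_n)(\zeta t-1)^{\beta_n}$. If $n\ge2$, then $\beta_n\le\sqrt2-1<\frac12$, and so $I_n>0$. If $n=1$, then $\frac12<\beta_1<1$, and the real part of the integrand in \eqref{In} decreases strictly to $-\infty$ as $\zeta$ increases. Clearly $I_1(1)>0$. Finally, $\phi_*'(1)\ne0$ by uniqueness for the differential equation.
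\end{proof}

\begin{proposition}\label{ray}
There is a closed interval $I\subset(0,1)$ centred at $s_*$ such that the following hold for $s_c\in I$.

\emph{(i)} There are unique $\Phi=\phi(r)\cos\theta\in\mathcal H$ and $\mathcal D\in\mathbb R$ such that
\[
(\Delta-q)\Phi=\mathcal Dx_1,\qquad \int_{B_1}\Phi x_1=1 .
\]
They satisfy $\|\Phi\|\ls1$, $\|\nabla\Phi\|\la1$, $\|\Phi\|_{C^3}\la y_1^{-2}$ and $\phi(\sqrt{s_c})\asymp1$. As $\de\to0$, $\mathcal D$ converges uniformly to a continuous function of $s_c$ that has the sign of $s_*-s_c$. If also $s_c\to s_*$, then $\phi\to\phi_*$ uniformly and $\phi'(1)\to\phi_*'(1)$.

\emph{(ii)} For bounded $u_0$ with $\bar u_0=0$ there are unique $u_1\in\mathcal H$ and $\mathbf a^\flat\in\mathbb R^2$ such that
\[
(\Delta-q)u_1=qu_0+\mathbf a^\flat\cdot x,\qquad\int_{B_1}(u_0+u_1)x=0 .
\]
The map $u_0\mapsto u_1$ commutes with rotations, and $\|u_1\|_{C^1}+|\mathbf a^\flat|\la\|u_0\|$.
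\end{proposition}

\begin{proof}
The operator $(u,\mathbf a)\mapsto((\Delta-4/y)u-\mathbf a\cdot x,\int ux)$ has index zero. It is injective at $s_c=s_*$. Indeed, pairing with the kernel in Lemma \ref{kernel} gives $\mathbf a=0$, and the moment condition then gives $u=0$. Hence this operator and its version with $q$ have uniformly bounded inverses for $s_c$ near $s_*$, and the inverses converge as $\de\to0$.

For functions $\phi(r)\cos\theta$ the $H^1$ norm controls the supremum. This gives the convergence of $\phi$, and the differential equation gives that of $\phi'(1)$. In the limit $\de\to0$, Green's formula with $rI_1(s/s_c)\cos\theta$ reads
\[
\mathcal D\int_0^1r^3I_1(s/s_c)\,dr=I_1(1/s_c)\,\phi'(1).
\]
This determines the sign of $\mathcal D$ if $I$ is small.

In (ii) we use $\int|q|\,dr\ls\ell$ and the trace theorem on circles. They give $\|u_1\|_{H^1}+|\mathbf a^\flat|\la\|u_0\|$. The Green function is bounded in $L^2$ of each circle, so $\|u_1\|\la\|u_0\|$. Since $\sup_x\int|q(x')||x-x'|^{-1}dx'\ls\ell^2$, the gradient bound follows. The same argument bounds $\nabla\Phi$, and the equation bounds its higher derivatives.
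\end{proof}

We fix $r_1<1$ with $r_1^2>\max I$. Next we define $A_*$. On $\mathbb R\times\mathbb T$ let $H_0=Y^2/4+\cos\theta$. Put $p_0=0$ where $H_0\le1$, and
\[
p_0=\frac{|Y|}{2m_0(H_0)}\quad\text{where }H_0>1,\qquad m_0(t)=\frac1{2\pi}\int_0^{2\pi}\sqrt{t-\cos\theta}\,d\theta .
\]
Then $1-p_0=O(Y^{-2})$. Integration in the variables $(H_0,\theta)$ shows that $\iint p_0(p_0-1)\,dYd\theta=0$. Consequently
\begin{equation}\label{J}
\begin{aligned}
j_*&:=\iint(1-p_0)=\iint(1-p_0)^2>0,\\
J_*&:=2j_*+\iint p_0(p_0^2-1)=\iint(2+p_0)(1-p_0)^2>0 .
\end{aligned}
\end{equation}
Let $A_*$ be the unique positive zero of
\begin{equation}\label{amp}
\mathcal T(A)=\frac{\phi_*'(1)^2}{2\sqrt{2c_*}}A^2-\frac{s_*J_*}{\pi}\big(A\phi_*(\sqrt{s_*})\big)^{1/2}.
\end{equation}

\subsection{Admissible stream functions and their streamlines}

We call
\[
\psi=\Psi+A\de^2\Phi+\psi^\flat,\qquad s_c\in I,\quad A\in[A_*/2,2A_*],
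\]
\emph{admissible} if in $B_1$
\begin{equation}\label{K1}
\begin{gathered}
|\psi^\flat|+|\nabla\psi^\flat|\le\ell\de,\qquad|\nabla^2\psi^\flat|\le\de_1,\qquad|\nabla\psi^\flat_\theta|\le\de_1^2,\qquad|\psi^\flat_{\theta\theta}|\le\de_2,\\
|\nabla^3\psi^\flat|\le\de^{-5/2},\qquad\|\psi^\flat\|_{C^{4,1/2}}\le\de^{-N_0},
\end{gathered}
\end{equation}
and on $r=1$
\begin{equation}\label{K2}
|\psi^\flat_\theta|\le\de^3\de_1^2,\qquad|\psi^\flat_{r\theta}|\le\de_2,\qquad\big|\overline{\psi^\flat_r}\big|\le\ell\de_1^2 .
\end{equation}
The constant $N_0$ is chosen in Section 4.3. All estimates below are uniform over admissible $\psi$.

We extend $\tp$ to a function supported in $B_{3/2}$, by a reflection of order five in $r$ followed by a radial cutoff. This extension commutes with $\p_\theta$. Since $\psi_\theta(0)=0$ and $|\nabla\tp(0)|=|\nabla\psi_\theta(0)|$, we have
\begin{equation}\label{basic}
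\begin{gathered}
|\nabla\tp|\ls\min(\ell\de,\ \de_1r+\de_1^2),\qquad|\nabla^2\tp|\ls\de_1,\\
|\psi_\theta|\ls\min(\de^2,\ \de_1^2r),\qquad|\nabla\psi_\theta|\ls\de_1^2 .
\end{gathered}
\end{equation}
In particular, $\psi$ has a nondegenerate maximum $x_o$ with $|x_o|\ls\de_1^2$.

In a fixed annulus around $y=0$ we have $\psi_{ss}=\frac12+O(\de_1)$. There $\psi(\cdot,\theta)$ has a unique minimum $\psi_0(\theta)$, attained at $s=s_0(\theta)$. The implicit function theorem gives $|s_0-s_c|\ls\ell\de$, $|s_0'|\ls\de_1^2$ and
\begin{equation}\label{centre}
\begin{gathered}
|\psi_s|=(1+O(\de_1))\sqrt{\psi-\psi_0},\qquad|\psi_\theta-\psi_0'|\ls\de_1^2|s-s_0|,\\
\psi_0''=-A'\de^2\cos\theta+O(\de_2),\qquad A':=A\phi(\sqrt{s_c}).
\end{gathered}
\end{equation}
So $\psi$ has exactly two further critical points: a minimum $x_e$ with $\theta$ near $\pi$, and a saddle $(s_\times,\theta_\times)$ with $\theta_\times$ near $0$. Let $\psi_\times=\max\psi_0$ be the saddle value. In the \emph{inner variables} $(Y,\theta)$, where $Y=(s-s_\times)/\de$, we have
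\begin{equation}\label{pend}
H:=\de^{-2}(\psi-\psi_\times)=\tfrac14Y^2+A'(\cos\theta-1)+O(\de^{1/20})\quad\text{in }C^2_{\rm loc}.
\end{equation}

The separatrix $\psi=\psi_\times$ divides the streamlines into three families. The \emph{eye} is the set $\{\psi<\psi_\times\}$. The \emph{inner} and \emph{outer} families surround $x_o$, and we call their members \emph{circulating}. Since $|\psi_0''|\ls\de^2$, we have
\begin{equation}\label{gl}
|\psi_0'|\ls\de\sqrt{\psi_\times-\psi_0},
\end{equation}
and hence $|\psi_\theta|\ls\de|\psi_s|$ on circulating streamlines in the annulus.

For a streamline $\gamma$, let $D_\gamma$ be the region it encloses and $l$ its length. Put
\[
\Gamma=\oint_\gamma|\nabla\psi|\,dl,\qquad T=\oint_\gamma\frac{dl}{|\nabla\psi|},\qquad d=\de+|s-s_\times| .
\]
Let $G=(\psi-\psi(x_e))^{1/2}$ in the eye and the outer family. In the inner family let $G=(\psi-\psi(x_e))^{1/2}(\psi(x_o)-\psi)^{1/2}$. Near $x_o$ we have $G\asymp l\asymp|x-x_o|$. On the other circulating streamlines in $B_4$ we have $G\asymp d$ and $l\asymp1$. In the eye, $l$ is comparable to the distance from $x_e$ in the inner variables, $G\asymp\de l$, and $|D_\gamma|\asymp\de l^2$. In all cases
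\begin{equation}\label{geo}
\max_\gamma|\nabla\psi|\asymp G,\qquad\Gamma\asymp Gl,\qquad
\Big|\frac{d\Gamma}{d\psi}\Big|\ls T\ls\frac lG\log\Big(2+\frac{\de^2}{|\psi-\psi_\times|}\Big).
\end{equation}
Here $d\Gamma/d\psi=\oint\Delta\psi\,dl/|\nabla\psi|$. In the annulus, the bound on $T=\oint|d\theta|/(2|\psi_s|)$ follows from \eqref{centre}.

A \emph{block} is a connected component, within one family, of a set $\{2^{-k-1}<G\le2^{-k}\}$. By \eqref{geo} its area is $O(\Gamma)$. The set $\{G\ge h\}\cap B_3$ is covered by $O(\ell)$ blocks.

A \emph{first integral} is a continuous function that is constant on each streamline. Every streamline $\gamma\subset B_3$ is reached from $\p B_3$ by a unique path of nested streamlines. Let $\varphi_\gamma$ be the first integral that vanishes outside $B_3$, increases by $|d\psi|/\Gamma$ along this path, and is locally constant elsewhere. Thus $|\nabla\varphi_\gamma|\ls1/l$. For $v$ supported in $B_3$, define the first integral
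\[
\Pi v(\gamma)=\int\nabla v\cdot\nabla\varphi_\gamma\,dx .
\]
By the coarea formula, $\Pi v=v$ for Lipschitz first integrals. For $v\in C^2_c(B_3)$, integration by parts gives
\begin{equation}\label{Pi}
\Pi v(\gamma)=\frac1\ka\int\varphi_\gamma\,\cL v,\qquad
|\nabla\Pi v|\ls\frac1{\ka l}\Big|\int_{D_\gamma}\cL v\Big|\quad\text{on }\gamma .
\end{equation}

\subsection{Prandtl--Batchelor profiles}

If $\cL w=4\ka$, then the outward flux of $\nabla w$ through $\gamma$ is $-4|D_\gamma|$. Let $F$ be the first integral with the same fluxes that equals $W$ for $r\ge3/2$. It increases inwards by $4|D_\gamma|\,|d\psi|/\Gamma$. Put $\tF=F-W$ and $p=-F_s$.

\begin{lemma}\label{Flem}
We have $|\nabla F|\ls|D_\gamma|/l\ls l$ and
\begin{equation}\label{tF}
|\nabla\tF|\ls\frac{\de^2}{d^2}+\frac{\de_1^2}{d},\qquad|\tF|\ls\de,\qquad|\tF|\ls\de_1^2\ \text{ for }r\ge r_1 .
\end{equation}
Moreover $\|\nabla F\|_{BV(B_3)}\la1$. If $\gamma$ is circulating, then $\|E\varphi_\gamma\nabla F\|_{BV(B_3)}\la1$.
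\end{lemma}

\begin{proof}
The first bound follows from \eqref{geo}. It implies the gradient bound in \eqref{tF} where $d\ls\de$ or $r\ls\de_1^2$.

Elsewhere $|\psi_s|\asymp d$, and streamlines are graphs with $ds/d\theta=-\psi_\theta/\psi_s$. We use \eqref{basic}, together with $|E\psi_\theta|\ls r\de_1^2$ and $|\p_sE\psi|\ls1$. They show that the relative oscillations of $s$ and $E\psi$ along a streamline are $O(\epsilon_*)$, where
\[
\epsilon_*=r^{-1}\big(\de^2/d^2+\de_1^2/d\big).
\]
On such a graph,
\begin{equation}\label{graph}
|D_\gamma|=\frac12\oint s\,d\theta,\qquad\Gamma=2\oint|E\psi|\Big(1+\frac{\psi_\theta^2}{4(E\psi)^2}\Big)d\theta .
\end{equation}
It follows that
\begin{equation}\label{far}
4\pi|E\psi|/\Gamma=1+O(\epsilon_*),\qquad p=1+O(\epsilon_*),\qquad|F_\theta|\ls|\psi_\theta|/d .
\end{equation}
This proves the gradient bound. Integration from $r=3/2$ gives the rest of \eqref{tF}.

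Regard $F$ as a function of $\psi$ in each family. Then $|F'|=4|D_\gamma|/\Gamma$ and $\Gamma|F''|\ls T(1+|F'|)$. By the coarea formula, the integral of $|\nabla^2F|$ over each family is at most $C\int(1+|F'|)\,dx\ls\ell$. The jump of $\nabla F$ on the separatrix is bounded.

Finally, on the path defining $\varphi_\gamma$ we have $\nabla\varphi_\gamma=\nabla F/(4|D|)$, where $|D|$ is the area enclosed by the streamline through the point. So, away from $x_o$, $E\varphi_\gamma\nabla F$ is a product of bounded functions with variation $O(\ell)$. Near $x_o$ it is bounded and its gradient off $\gamma$ is $O(1/l)$, which is integrable.
\end{proof}

For the vorticity we need a second first integral. Put
\[
g_F=8F-2|\nabla F|^2+4\Delta\psi=8\tF+4\Delta\tp+16E\tF-2|\nabla\tF|^2 .
\]
On circulating streamlines let $\cZ(\gamma)=\int g_FE\varphi_\gamma\,dx$, and extend $\cZ$ continuously by a constant in the eye. Since $x\cdot n\,dl=s\,d\theta$, in the circulating families we have
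\begin{equation}\label{dZ}
d\cZ=-\frac14\langle g_F\rangle\,dF,\qquad\langle g_F\rangle=\frac{\oint g_Fs\,d\theta}{\oint s\,d\theta},\qquad|\nabla\cZ|\ls\max_\gamma r|g_F|\ls1 .
\end{equation}
Our approximations of $w$ and $Z$ are $F$ and
\[
Z^a=s_c^{-1}\big(\cZ+E(F^2-4\psi)\big).
\]
The next lemma computes their jump across the eye.

\begin{lemma}\label{jump}
We have $|\cZ|+|Z^a|\ls\ell\de$, and $\cZ=4E\tp+o(\de)$ on $r=1$. Uniformly for $|y|\ge y_1$,
\[
\tF=-\frac{j_*\sqrt{A'}}{2\pi}\,\de\,\mathbf 1_{y<0}+o(\de),\qquad
Z^a-2\tF=\frac{J_*\sqrt{A'}}{\pi}\,\de\,\mathbf 1_{y<0}+o(\de).
\]
\end{lemma}

\begin{proof}
By \eqref{pend} and \eqref{graph}, $p-p_0(Y/\sqrt{A'},\theta)$ and $F_\theta$ tend to zero boundedly and in measure on bounded sets of the inner variables. By \eqref{tF}, the integral of $|\nabla\tF|$ over $\{d\ge k\de\}$ is at most $C\de/k+o(\de)$. Now integrate $\tF_s=1-p$ and note that $F_\theta=o(\de)$ for $|y|\ge y_1$. We obtain the formula for $\tF$. Write $j=j_*\sqrt{A'}\de/(2\pi)$.

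For $x\in\gamma$, \eqref{far} gives
\[
\int_{B_2}\big|4\pi E\varphi_\gamma(x')+\mathbf 1_{|x'|>|x|}\big|\,dx'\ls\de .
\]
Since $|\tF|+|\Delta\tp|\ls\de_1$ and $|E\tp_{\neq}|\ls\de_1^2$, it follows that
\[
\cZ=4E\tp-2\int_s^\infty\overline{\tF}\,ds+\int\big(16E\tF-2|\nabla\tF|^2\big)E\varphi_\gamma\,dx'+O(\de_1^2).
\]
The last integral is $O(\de)$, and it is $o(\de)$ if $y\ge y_1$. For $y\le-y_1$ we pass to the inner variables, where $dx'=\frac\de2dYd\theta$. The two factors converge to $8s_c(1-p_0^2)$ and $-p_0/(4\pi)$. So the integral equals
\[
\frac{s_c\sqrt{A'}\,\de}{\pi}\iint p_0(p_0^2-1)+o(\de).
\]
On the other hand,
\[
E(F^2-4\psi)=-4E\tp-2s\tF+2FE\tF,\qquad|FE\tF|\ls\ell(\de^2/d+\de_1^2).
\]
The terms $4E\tp$ cancel in $Z^a$. For $y\le-y_1$, the terms $-2\int_s^\infty\overline{\tF}$ and $-2s\tF$ add up to $2js_c+o(\de)$. The lemma now follows from \eqref{J}.
\end{proof}

The following lemma explains the principal value in the Euler equation.

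\begin{lemma}\label{parity}
In $B_1$ we have
\[
\p_\theta(\cZ/s_c-2F)=q\psi_\theta+K_s+e_0 ,
\]
where $K$ is Lipschitz and supported in $|y|\le3y_1$, and
\[
|K|+|K_\theta|\ls\ell\de^2,\qquad|K_s|\ls\de,\qquad|e_0|\ls\de_1^2\mathbf 1_{|y|\le3y_1}+\de_1^3y_1^{-3}.
\]
\end{lemma}

\begin{proof}
The left side is $\cQ\psi_\theta$. In the eye $\cQ=-2F'=O(1)$. Elsewhere $\cQ=-(2+\langle g_F\rangle/(4s_c))F'$ by \eqref{dZ}.

Suppose that $|y|\ge y_1$ and $r\ge\de_1$. Then $g_F=O(\de_1)$, $F'=-p/\psi_s$ and $\psi_s=y/2+O(\de_1)$. By \eqref{far}, $\cQ=4/y+O(\de_1y_1^{-2})$. If $r\le\de_1$, then $\psi_\theta$, $F_\theta$ and $\cZ_\theta$ are all $O(\de_1^3)$. Hence
\[
\big(1-\chi(\psi/y_1^2)\big)\cQ\psi_\theta=q\psi_\theta+O(\de_1^3y_1^{-3}).
\]

Now let $|y|\le3y_1$. For $t\ge\psi_\times$ put $m_k(t)=\overline{(t-\psi_0)^{k/2}}$. By \eqref{centre}, \eqref{gl} and \eqref{graph},
\[
F'=\mp m_1^{-1}\big(1+O(d+\de_1)\big),\qquad\langle g_F\rangle=8s_c(1-m_2/m_1^2)+O(d+\de_1),
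\]
with the upper sign in the outer family and the lower sign in the inner one. Thus
\[
\cQ=\pm\cQ_0(\psi)+O(1+\de_1/d),\qquad\cQ_0=\frac{4-2m_2/m_1^2}{m_1},\qquad|\cQ_0(t)|\ls(t-\psi_\times+\de^2)^{-1/2}.
\]
The same function $\cQ_0$ appears on both sides of the eye. We can therefore define
\[
K=-\psi_0'(\theta)\int_{\max(\psi,\psi_\times)}^\infty\frac{\chi(t/y_1^2)\,\cQ_0(t)}{\sqrt{t-\psi_0(\theta)}}\,dt .
\]
By \eqref{centre}, $K_s=\chi(\psi/y_1^2)\cQ\psi_\theta+O(\de_1^2)$. The integral is $O(\ell)$. By \eqref{gl}, its $\theta$-derivative is $O(1)$. This gives the bounds on $K$.
\end{proof}

\section{Linear stability estimates}

In this section $\psi$ is admissible. We change $\Psi$ outside $B_4$ to a smooth radial function that is constant outside $B_5$. Let $\mathsf P_t=e^{-t\cL}$ on $\mathbb R^2$.

\subsection{Gradient estimate}

We use a pointwise version of H\'erau's hypoelliptic functional \cite{He}; see also \cite{Ba}.

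\begin{lemma}\label{grad}
For $0<t\le1/\de_1$ and $v\in C_c^2(\mathbb R^2)$,
\[
\|\nabla\mathsf P_tv\|\ls(\ka t)^{-1/2}\|v\|,\qquad\|r\p_\theta\mathsf P_tv\|_{L^\infty(B_4)}\ls(\ka t^3)^{-1/2}\|v\| .
\]
Consequently
\begin{equation}\label{gr}
\|\nabla v\|\ls(\ka t)^{-1/2}\big(\|v\|+t\|\cL v\|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $u=\mathsf P_tv$ and $\omega=4\Psi_{ss}$, so that $\omega=2$ in $B_4$. Put
\[
Q_1=|\nabla u|^2,\qquad Q_2=\omega\,ru_r\,u_\theta,\qquad Q_3=\omega^2s\,u_\theta^2 .
\]
Then $|Q_2|\le\sqrt{Q_1Q_3}$. Let a dot denote the result of applying $\p_t+\cL$ and omitting the terms that contain $\ka$. By \eqref{basic},
\begin{align*}
(u_\theta)^{\cdot}&=-\{\psi_\theta,u\}=O(\de_1^2)|\nabla u|,\\
(ru_r)^{\cdot}&=-2\{E\psi-\psi,u\}=-\omega su_\theta+O(\de_1r+\de_1^2)|\nabla u|,
\end{align*}
and $\dot s=O(\de_1^2)$. Using also $|u_\theta|\le r|\nabla u|$, we find
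\begin{gather*}
\dot Q_1\le-2Q_2+C\de_1Q_1,\qquad\dot Q_3\le C\de_1^2\sqrt{Q_1Q_3},\\
\dot Q_2\le-Q_3+C\de_1\sqrt{Q_1Q_3}+C\de_1^2Q_1 .
\end{gather*}
Let $Q=4tQ_1+t^2Q_2+\frac14t^3Q_3$. Then $Q\gtrsim tQ_1+t^3Q_3$, and for $t\le1/\de_1$
\[
\dot Q\le-\tfrac14t^2Q_3+Ct\sqrt{Q_1Q_3}+CQ_1\le CQ_1 .
\]
Write $Q=\mathbb A\nabla u\cdot\nabla u$. We have $\mathbb A\ge3t$ and $|\nabla\mathbb A|+|\nabla^2\mathbb A|\ls t\de_1^{-2}$. So the omitted terms are at most
\[
\ka t\big(-6|\nabla^2u|^2+C\de_1^{-2}(|\nabla u||\nabla^2u|+Q_1)\big)\le C\ka\de_1^{-5}Q_1\le Q_1 .
\]
Since $(\p_t+\cL)u^2=-2\ka Q_1$, the function $\ka Q+Cu^2$ is a subsolution for large $C$. The maximum principle gives the first two bounds. The identity $v=\mathsf P_tv+\int_0^t\mathsf P_{t'}\cL v\,dt'$ gives \eqref{gr}.
\end{proof}

\subsection{Linear stability estimate}

The next proposition is a quantitative form of averaging on the graph of streamlines \cite{FW}. Related oscillation estimates for cellular flows appear in \cite{NPR}.

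\begin{proposition}\label{stab}
For $v\in C^2_c(B_3)$ we have $\|v\|\la\de^{-1}\|\cL v\|+\|\Pi v\|$.
\end{proposition}

\begin{proof}
Put $f=\cL v$, $M=\ell^8$ and
\[
\cO=\ell^{-3}\|v\|+M^7\de^{-1}\|f\| .
\]
Call a streamline \emph{regular} if $G\ge M^3h$ and $|\psi-\psi_\times|\ge2MhG$ on it. The other streamlines fill two small neighbourhoods of $x_o$ and $x_e$, and a neighbourhood of the separatrix in which $|\psi-\psi_\times|\ls Mh\de$. Let $U_\rho(\gamma)$ be the component of $\{|\psi-\psi(\gamma)|<\rho\,G(\gamma)\}$ containing $\gamma$.

Appendix B provides a neighbourhood $\mathcal N$ of the saddle, of fixed size in the inner variables, and a function $\Lambda_0$ such that
\begin{equation}\label{L0}
|\Lambda_0|\ls\ell,\q\quad\cL\Lambda_0\ge2\de\ \text{ in }\mathcal N,\qquad\cL\Lambda_0\ge-C\ell\de\ \text{ everywhere}.
\end{equation}

{\bf Step 1:} {\it A transversal with small oscillation.}
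Let $G(\gamma)\ge M^3h$. By \eqref{geo}, $U_{2M^2h}(\gamma)$ has area $O(\ell\,lM^2h)$. Multiply the equation by $\zeta^2v$, where $\zeta$ is a cutoff of this set depending only on $\psi$. The convection term drops out, and
\[
\int_{U_{M^2h}}|\nabla v|^2\ls\frac{\ell\,l}{M^2h}\big(\|v\|+M^4\de^{-1}\|f\|\big)^2 .
\]
The set $U_{CMh}(\gamma)$ is crossed by a family of segments of length $O(Mh)$ and of total width comparable to $l$. For circulating streamlines take rays from $x_o$ with direction near $\theta=\pi$. In the eye take segments $\theta=\text{const}$ on one side of $x_e$, within a small multiple of $l$ from it. By Fubini's theorem and the Cauchy--Schwarz inequality, one of these segments, $\Sigma$, satisfies $\osc_\Sigma v\ls\cO$. The same holds for segments across either branch of the separatrix.

{\bf Step 2:} {\it Regular streamlines.}
Let $\gamma$ be regular, and cut the annulus $U_{Mh}(\gamma)$ along $\Sigma$. On the cut annulus define an angle $\vartheta$, oriented with the flow. If $\gamma$ is circulating, $\vartheta$ is the polar angle about $x_o$, which is harmonic. In the eye, $\vartheta$ is the polar angle about $x_e$ in the inner variables, and $\ka|\Delta\vartheta|\ls\ka/G^2\le\de M^{-6}$.

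By \eqref{basic}, \eqref{pend} and \eqref{gl}, we have $\cL\vartheta\gtrsim\de$ outside $\mathcal N$ and $\cL\vartheta\ge-C\de^{21/20}$ in $\mathcal N$. In the eye this is because the angular velocity of the limiting pendulum has the sign of $\frac12Y^2+A'(\theta-\pi)\sin(\theta-\pi)$. Hence $\Lambda=C\ell\vartheta+\Lambda_0+\text{const}$ satisfies
\[
0\le\Lambda\ls\ell^2,\qquad\cL\Lambda\ge\de .
\]
The function
\[
\mathcal B=\frac{(\psi-\psi(\gamma))^2}{(MhG(\gamma))^2}+CM^{-2}\Lambda
\]
is a nonnegative supersolution, because $\ka=\de h^2$. It is at least $1$ on the two streamlines bounding the annulus. By the maximum principle,
\[
v\le\sup_\Sigma v+2\|v\|\mathcal B+\de^{-1}\|f\|\Lambda .
\]
The same applies to $-v$. Since $\mathcal B\ls\ell^2M^{-2}$ on $\gamma$, we obtain $\osc_\gamma v\ls\cO$.

{\bf Step 3:} {\it The three exceptional regions.}
Near $x_o$ and near $x_e$, the function $\cL\psi=-\ka\Delta\psi$ has a fixed sign and is of size $\ka$. We use $\psi$ as a barrier. The oscillation of $v$ in each of the two small regions is then at most its oscillation on the boundary plus $C(M^3h)^2\|f\|/\ka$. This is $O(\cO)$.

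The third region is bounded by three regular streamlines. By Steps 1 and 2, the oscillation of $v$ on their union is $O(\cO)$. In this region $|\nabla\psi|\gtrsim\de$ outside $\mathcal N$. Therefore
\[
\cL\Big(\Lambda_0-C\ell\,\frac{(\psi-\psi_\times)^2}{(\de h)^2}\Big)\ge\de .
\]
This barrier has size $O(\ell M^2)$. So the oscillation of $v$ in the region is again $O(\cO)$.

{\bf Step 4:} {\it The averages.}
Let $m(\gamma)=\Gamma^{-1}\oint_\gamma v|\nabla\psi|\,dl$. The divergence theorem for $v\nabla\psi$ and for $\nabla\psi$ gives, in each family,
\[
\frac{d}{d\psi}(m-\Pi v)=\frac1\Gamma\oint_\gamma(v-m)\Delta\psi\,\frac{dl}{|\nabla\psi|}.
\]
Over the regular part of a block, $m-\Pi v$ thus changes by $O(\cO)$. We start from $\p B_3$, add up the $O(\ell)$ blocks, and use Step 3 in the exceptional regions. This gives $\|v\|\ls\|\Pi v\|+\ell\cO$. The term $\ell^{-2}\|v\|$ is absorbed by the left side.
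\end{proof}

\begin{corollary}\label{cor}
Let $v\in C_c^2(B_{5/2})$, and let $v_0$ be a Lipschitz first integral supported in $B_{5/2}$. Put
\[
\mathcal E=\de^{-1}\|\cL v\|+\|\Pi v-v_0\|+h\|\nabla v_0\| .
\]
Then $v=v_0^h+e$, where $\|v_0^h-v_0\|+h\|\nabla v_0^h\|\ls h\|\nabla v_0\|$ and
\[
\|e\|+\de^{-1}\|\cL e\|\la\mathcal E .
\]
Moreover $\|\nabla v\|\la\de^{-\eta/2}\mathcal E/h$.
\end{corollary}

\begin{proof}
In each family, $v_0$ is Lipschitz in the variable $\rho=\int d\psi/G$, with constant $O(\|\nabla v_0\|)$. Freeze it within distance $2h$ of the three critical levels, and mollify in $\rho$ at scale $h$. Since $|\nabla\rho|\ls1$ and $|\Delta\rho|\ls1/G$, the resulting first integral satisfies
\[
|\cL v_0^h|=\ka|\Delta v_0^h|\ls\de h\|\nabla v_0\| .
\]
Apply Proposition \ref{stab} to $e=v-v_0^h$, and then \eqref{gr} with $t=1/\de_1$.
\end{proof}

\subsection{An averaging lemma}

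Let $\Delta^{-1}$ be the Dirichlet inverse on $B_1$. We use the standard estimates
\begin{align}
\|\nabla\Delta^{-1}\dv\mathbf f\|&\ls\ell\|\mathbf f\|+\ka,\qquad\|\Delta^{-1}f\|_{C^{k+2}}\ls\ell\|f\|_{C^k}+\ka,\label{CZ}\\
\|\nabla\Delta^{-1}f\|+\|\Delta^{-1}\dv\mathbf f\|&\ls\ell\int_0^1\sup_\theta(|f|+|\mathbf f|)\,dr+\ka .\label{pot}
\end{align}
In \eqref{CZ}, the norms of $\mathbf f$ in $C^{1/2}$ and of $f$ in $C^{k,1/2}$ must be polynomially bounded. The estimate follows by interpolating between the $L^p$ estimate with $p=\ell$ and the Schauder estimate. In \eqref{pot}, the supremum norms must be polynomially bounded. The estimate follows by integrating $|x-x'|^{-1}$ over circles. Wherever we use them, these polynomial bounds are explicit or follow from local elliptic estimates at scale $\ka$.

The next lemma gains a power of $\de$ over \eqref{CZ}. Its proof uses the splitting familiar from velocity averaging \cite{GLPS}.

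\begin{lemma}\label{avg}
For $v\in C_c^2(B_3)$ we have $\|\nabla\Delta^{-1}v_\theta\|\la\de^{1/10}\big(\|v\|+\de^{-1}\|\cL v\|\big)$.
\end{lemma}

\begin{proof}
Assume that the bracket equals $1$. Put $\omega_0=s-s_\times$, $\chi_0=\chi(|\omega_0|\de^{-7/4})$ and $t=\de^{-9/10}$. Then $\|v-\mathsf P_tv\|\le\de^{1/10}$. By Lemma \ref{grad}, $|\chi_0\p_\theta\mathsf P_tv|\ls\de^{-33/20}$. In the decomposition
\[
\chi_0v_\theta=\dv\big(x^\perp\chi_0(v-\mathsf P_tv)\big)+\chi_0\p_\theta\mathsf P_tv
\]
we apply \eqref{CZ} to the first term and \eqref{pot} to the second. Each contributes $O(\ell\de^{1/10})$.

For the remaining part, write
\[
\omega_0v_\theta=\cL v+\dv\mathbf f,\qquad\mathbf f=\ka\nabla v-(\nabla^\perp\psi-\omega_0x^\perp)v .
\]
By \eqref{gr} with $t=1$, \eqref{basic} and the vanishing of $\nabla\psi$ at the saddle, $|\mathbf f|\ls\de_1|\omega_0|+\de_1^2$. With $\zeta=(1-\chi_0)/\omega_0$ we have
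\[
(1-\chi_0)v_\theta=\dv(\zeta\mathbf f)+\zeta\cL v-\nabla\zeta\cdot\mathbf f .
\]
By \eqref{CZ} and \eqref{pot}, this contributes $O(\ell\de_1^2\de^{-7/4}+\ell^2\de_1)$, which is smaller.
\end{proof}

\section{Existence for the error equations}

We define a map in three stages. Given $\psi$, we solve for $w$ and $Z$ while ignoring the wall. We then add a wall layer, and finally compute a new $\psi$. Two auxiliary unknowns $f_1,f_2$ on $B_1$, with
\begin{equation}\label{K3}
\|f_1\|_{C^{1,1/2}}+\|f_2\|_{C^{1/2}}\le\ka^{20},
\end{equation}
account for the terms $\alpha^2\mathcal F_i$ and for cutting off the wall layer. We extend them to $B_{3/2}$ in the same way as $\tp$.

\subsection{Interior equations}

Let $w$ and then $Z$ solve the linear Dirichlet problems
\begin{equation}\label{int}
\cL w=4\ka+f_1,\quad\cL Z=-S_\theta+f_2\quad\text{in }B_2,\qquad\tw=Z=0\quad\text{on }\p B_2 .
\end{equation}

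\begin{proposition}\label{interior}
The following estimates hold on $\bar B_1$.

\emph{(i)} We have $|w-F|\la h$, $|Z|\la\de^{1-\eta/2}$ and
\[
|\nabla w|+\de^3|\nabla^2w|+\de^2|\nabla Z|\ls\de^{-\eta}.
\]
For $r\ge r_1$ we have $|w_\theta|\ls\de^2$ and $|Z_\theta|\ls\de^{-\eta}$.

\emph{(ii)} We have
\[
\Big|\int_{B_r}(Z-2\tw)\Big|\ls\de r^2,\qquad\int_{B_1}(Z-2\tw)=s_cJ_*\sqrt{A'}\,\de+o(\de),\qquad\bar Z(1)=o(\de).
\]

\emph{(iii)} The function $u=\Delta^{-1}\p_\theta(Z-2w-q\psi)$ satisfies
\[
\|\nabla u\|\la\de^{2-3\eta/2},\qquad\|u\|+\|u_\theta\|+\|\nabla u\|_{L^\infty(\p B_1)}\le\de^{2.08}.
\]
\end{proposition}

\begin{proof}
{\bf Step 1:} {\it Reductions.}
The energy estimate and Schauder estimates at scale $\ka$ bound the solution operator $C^{1/2}\to C^{2,1/2}$ by $C\ka^{-5}$. So $f_1,f_2$ change $w$ and $Z$ by $O(\ka^{10})$ in $C^2$, and we may assume $f_1=f_2=0$.

In $3/2\le r\le2$ we have $\cL=y\p_\theta-\ka\Delta$ with $y\ge1$. The means of $\tw$ and $Z$ vanish there, since their fluxes through circles and their boundary values vanish. As in \cite{FGLT}, test $\cL\tw=0$ with $\zeta^2\tw_\theta$ and $\zeta^2\tw$, where $\zeta$ is radial and vanishes near $r=3/2$. This gives
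\[
\|\zeta\tw_\theta\|_{L^2}\ls\ka\|\zeta'\tw_r\|_{L^2},\qquad\|\zeta\nabla\tw\|_{L^2}\ls\|\zeta'\tw\|_{L^2}.
\]
We iterate on nested annuli, using the Poincar\'e inequality in $\theta$. It follows that $\tw$ and all its derivatives are $O(\ka^n)$ for $r\ge7/4$ and every $n$. The same then holds for $Z$ near $r=2$.

We cut off $\tw$ and $Z$ there and extend them by zero. They are now compactly supported in $B_2$, as is $S$. The equations hold on $B_4$ up to errors that are $O(\ka^n)$ in $C^n$ for every $n$. We omit these errors below.

{\bf Step 2:} {\it The axial velocity.}
Let $v=w-F$. By the definition of $F$, $\Pi v=0$. Apply Corollary \ref{cor} to $w$ and $F$, both multiplied by a radial cutoff equal to $1$ on $B_2$. Then apply \eqref{gr} with $t=1$ to the first derivatives. We obtain
\begin{equation}\label{w}
\|v\|\la h,\qquad\|\nabla\tw\|\la\de^{-\eta/2},\qquad\|\nabla^2\tw\|\la\de^{-3-\eta/2}.
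\end{equation}
We have $\cL v=\ka(4+\Delta F)$, and $4+\Delta F$ is a measure of mass at most $\ell^C$ by Lemma \ref{Flem}. Testing with $v$ gives
\begin{equation}\label{en}
\int|\nabla v|^2\la h .
\end{equation}

{\bf Step 3:} {\it The function $S$.}
We have $\cL S=\ka g$, where
\[
g=8w-2|\nabla w|^2+4\Delta\psi=8\tw+4\Delta\tp+16E\tw-2|\nabla\tw|^2 .
\]
By \eqref{w} and \eqref{en}, $\int_{D_\gamma}(|\nabla v|+|\nabla v|^2)\la\de^{-\eta/2}h^{1/2}l$. Together with \eqref{tF} and \eqref{basic}, this gives
\begin{equation}\label{g}
\Big|\int_{D_\gamma}g\Big|\la\de l,\qquad\int_{D_\gamma}|g|\la\de_1l .
\end{equation}
In the first bound the term $\Delta\tp$ is converted to a boundary integral. From \eqref{w} and \eqref{K1} we also have
\begin{equation}\label{g2}
\|g\|\la\de^{-\eta},\qquad\ka\|\nabla g\|+\ka\|\nabla^2S\|+\|\{\psi,S\}\|\la\de^{3-\eta}.
\end{equation}
By \eqref{Pi} and \eqref{g}, $|\nabla\Pi S|\la\de$. Corollary \ref{cor} with $v_0=\Pi S$ gives
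\begin{equation}\label{S1}
\|\nabla S\|\la\de^{1-\eta/2}.
\end{equation}

Commuting with the dilation $E$ gives $\cL ES=(E+1)\cL S-\{E\psi,S\}$. Also $E\psi=\frac12s_cy+2\psi+\mu$, where $\mu=(E-2)\tp$. Therefore
\begin{equation}\label{comm}
\cL ES=-s_cS_\theta-\{\mu,S\}-2\{\psi,S\}+\ka(E+1)g .
\end{equation}
By \eqref{basic}, $|\nabla\mu|\ls\de_1r+\de_1^2$ and $|\mu_\theta|\ls\de_1^2r$. Next, $\cL S_\theta=-\{\psi_\theta,S\}+\ka g_\theta$, so $\|\cL S_\theta\|\la\de^{3-5\eta/2}$. With $t=1/\de_1$ we have
\[
S_\theta=\frac1t\int_0^t\mathsf P_{t'}S_\theta\,dt'+O(t\|\cL S_\theta\|).
\]
In the integral we substitute for $S_\theta$ from \eqref{comm}, and use $\int_0^t\mathsf P_{t'}\cL ES\,dt'=ES-\mathsf P_tES$. This yields
\begin{equation}\label{S2}
\|S_\theta\|\la\de^{2-3\eta/2}.
\end{equation}
For $r\ge r_1$, the identity $2\psi_sS_\theta=\{\psi,S\}+2\psi_\theta S_s$ gives
\begin{equation}\label{S3}
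|S_\theta|\ls\de^{3-2\eta}.
\end{equation}
There $w_\theta=(S_\theta+4\psi_\theta)/(2w)=O(\de^2)$.

{\bf Step 4:} {\it The vorticity.}
Put $Z_1=s_cZ-ES$. By \eqref{comm}, the term $S_\theta$ drops out of its equation:
\begin{equation}\label{Z1}
\cL Z_1=\{\mu,S\}+2\{\psi,S\}-\ka(E+1)g .
\end{equation}
We have $|\{\mu,S\}|\ls\de_1|S_\theta|+\de_1^2|\nabla S|$. Hence $\|\cL Z_1\|\la\de^{3-3\eta}$. We claim that
\begin{equation}\label{claim}
\|\Pi Z_1-\cZ\|\la\de^{2-3\eta}.
\end{equation}
By \eqref{Pi}, $\Pi Z_1$ varies by at most $Ch^2\|\cL Z_1\|/\ka$ on each component of $\{G\le h\}$, and $\cZ$ varies by $O(h)$. So it suffices to consider $G(\gamma)\ge h$. Since $(E+1)g=\frac12\dv(xg)$, \eqref{Pi} and \eqref{Z1} give
\begin{equation}\label{PiZ}
\Pi Z_1(\gamma)=\ka^{-1}\int\mu\,\{S,\varphi_\gamma\}+\int gE\varphi_\gamma .
\end{equation}

Consider the first integral over a block $\mathcal B$, or over the part of one that lies on the path to $\gamma$. The integral of $\{S,\varphi_\gamma\}$ over $\mathcal B$ is zero. So we may subtract from $\mu$ one of its values $\mu_0$ on $\mathcal B$. The contribution is then
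\[
\pm\int_{\mathcal B}\frac{\mu-\mu_0}{\Gamma}\,(\Delta S+g)\,dx .
\]
The bounds on $\nabla\mu$ and $\mu_\theta$ give $|\mu-\mu_0|\ls\de^{1-2\eta}G$ on $\mathcal B$. By \eqref{g}, the term with $g$ is at most $\ell^C\de^{2-3\eta}$. We integrate the other term by parts. From \eqref{geo},
\[
\int_{\p\mathcal B}\Gamma^{-1}dl+\int_{\mathcal B}|\nabla\Gamma^{-1}|\,dx\ls G^{-1},\qquad\int_{\mathcal B}\Gamma^{-1}dx\ls1 .
\]
So that term is $O(\de^{1-2\eta}\|\nabla S\|)$. There are $O(\ell)$ blocks, and hence the first integral in \eqref{PiZ} is at most $\ell^C\de^{2-3\eta}$.

On the circulating part of the path we use
\[
g-g_F=8v-4\nabla F\cdot\nabla v-2|\nabla v|^2,\qquad|E\varphi_\gamma|\ls1+\de_1^2/|x-x_o| .
\]
We integrate the middle term by parts, using Lemma \ref{Flem}. For the last term we use \eqref{en} where $|x-x_o|\ge\de_1^2$, and \eqref{w} elsewhere. Thus replacing $g$ by $g_F$ costs at most $\ell^Ch$, and the result is $\cZ(\gamma)$.

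In the eye, $g=8s_c-2|\nabla w|^2+O(\de_1)$. Let $\varphi$ be $\varphi_\gamma$ minus its value on the separatrix. Then $|\nabla\varphi|\ls1/l$ and $0\le\varphi\ls\de\log(C/l)$. Integrating over the eye, we get
\[
\int E\varphi=-\int\varphi=O(\de^2),\qquad\int\frac{\de_1+|\nabla F|^2}{l}\ls\de_1\de .
\]
It remains to bound $\int|\nabla v|^2/l$. Fix a small $l_0>0$. The part with $l\ge l_0$ is controlled by \eqref{en}. For $l\le2l_0$ the function $\Delta F$ is bounded, and the local energy estimate gives
\[
\int_{l\le l_0}|\nabla v|^2\ls\de\big(\de^{-2}\|v\|^2+\|v\|\big)\la\de^{7/2}.
\]
We use this where $l\ge\de^{5/4}$, and \eqref{w} where $l\le\de^{5/4}$. The total is at most $\ell^C\de^{9/4-\eta}$. This proves \eqref{claim}.

Corollary \ref{cor} now gives
\begin{equation}\label{e1}
Z_1=\cZ^h+e_1,\qquad\|\cZ^h-\cZ\|\ls h,\qquad\|e_1\|+\de^{-1}\|\cL e_1\|\la\de^{2-3\eta}.
\end{equation}
With \eqref{S1} and Lemma \ref{jump}, this gives $\|Z\|\la\de^{1-\eta/2}$. Apply \eqref{gr} with $t=1$ to $Z$ and then to $\nabla Z$. We get $\|\nabla Z\|\ls\de^{-2-\eta}$ and $\ka\|\nabla^2Z\|\ls\de^{-\eta}$. The identity $2\psi_sZ_\theta=2\psi_\theta Z_s+\ka\Delta Z-S_\theta$ completes the proof of (i).

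{\bf Step 5:} {\it The means.}
By \eqref{e1},
\[
Z=Z^a+s_c^{-1}E(w^2-F^2)+O(\de^{2-4\eta}).
\]
The integral of the middle term over $B_r$ is at most $\ell^Chr^2$. So the first two statements of (ii) follow from Lemma \ref{jump}.

For the third, integrate $\cL S=\ka g$ over $r>1$. This gives
\[
4\pi E\bar S(1)=\int_{r>1}g\,dx+\ka^{-1}\int_{r=1}\psi_{\neq}S_\theta\,d\theta .
\]
The last term is $O(\de^{2-4\eta})$, by \eqref{K2} and \eqref{S3}. By \eqref{tF}, \eqref{w} and \eqref{en}, only the term $4\Delta\tp$ of $g$ contributes more than $o(\de)$. Thus $E\bar S(1)=-4\overline{E\tp}(1)+o(\de)$. By Lemma \ref{jump}, this cancels $\bar Z_1(1)$ up to $o(\de)$.

{\bf Step 6:} {\it The nonzero modes.}
Put $e_2=(\cZ^h-\cZ)/s_c-2v$, so that $\|e_2\|\la h$. By Lemma \ref{parity},
\[
\Delta u=s_c^{-1}\p_\theta e_1+\p_\theta e_2+e_0+\big(s_c^{-1}ES_\theta+K_s\big).
\]
We treat the first three terms by Lemma \ref{avg}, \eqref{CZ} and \eqref{pot}, respectively. They contribute at most $\ell^C\de^{2.1-3\eta}$ to $\|\nabla u\|$. Note that $2.1-3\eta>2.08$.

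Let $u'$ be the contribution of the bracket. By \eqref{CZ} and \eqref{S2}, $\|\nabla u'\|\la\de^{2-3\eta/2}$. Since $K_s=\dv(Kx/2s)$, \eqref{pot} gives
\[
\|\p_\theta\Delta^{-1}K_s\|\la\de^2y_1 .
\]
For any $f$, the function $\Delta^{-1}Ef-(E-1)\Delta^{-1}f$ is harmonic, so $\|\Delta^{-1}Ef\|\ls\|\nabla\Delta^{-1}f\|$. We take $f=S_{\theta\theta}$ and apply Lemma \ref{avg} to $S_\theta$. This gives
\[
\|\p_\theta\Delta^{-1}ES_\theta\|\la\de^{2.1-3\eta}.
\]
Since $u'$ has zero mean in $\theta$, we conclude that $\|u'\|+\|u'_\theta\|\la\de^{2.1-3\eta}$. For $r\ge r_1$ we have $K=0$ and \eqref{S3}. The local form of \eqref{CZ} therefore gives the same bound for $\nabla u'$ on $\p B_1$.
\end{proof}

\subsection{Boundary layer near $r=1$}

Put $\e=\de^3=\sqrt\ka$ and $r=e^{-\e\xi}$ with $\xi\ge0$. We write
\[
\nabla_\e=(\p_\xi,\e\p_\theta),\qquad\Delta_\e=\p_\xi^2+\e^2\p_\theta^2,\qquad[f,g]=f_\theta g_\xi-f_\xi g_\theta .
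\]
Define $R$ by $\psi=\e(R-c_0\xi)$. By \eqref{K2} and \eqref{basic}, for $\xi\le4\ell^3$ we have
\begin{equation}\label{R}
|R_\xi|+|R_\theta|+|\nabla_\e R_\xi|+|\nabla_\e R_\theta|\la\de_1^2,\qquad|\Delta_\e R|\ls\e .
\end{equation}
We look for corrections $\e P$, $v$ and $\Xi/\e$ to $\psi$, $w$ and $Z$, where $\Xi=r^{-2}\Delta_\e P+2\e v$. With this choice the corrections cancel in the third equation of \eqref{sys}. They preserve the two equations in \eqref{int} if
\begin{equation}\label{BL}
\left\{\begin{aligned}
&(c_0\p_\theta-\Delta_\e)v+[R+P,v]+[P,w]=0,\\
&(c_0\p_\theta-\Delta_\e)\Xi+[R+P,\Xi]+\e[P,Z]+\e r^2\p_\theta(2wv+v^2-4\e P)=0 .
\end{aligned}\right.
\end{equation}
Let $\sigma=1/\ell$, and denote Fourier coefficients in $\theta$ by a subscript $n$. At $\xi=0$ we require
\begin{equation}\label{BC}
v_{\neq}=-w_{\neq},\qquad(P_\xi)_{\neq}=b:=(\psi_r)_{\neq}\big|_{r=1},\qquad P_n=0\ \text{ if }\e|n|>2\sigma .
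\end{equation}
The remaining modes of $P$ at the wall are passed on to the interior, as the boundary value
\[
\varrho=-\e P_{\neq}|_{\xi=0}.
\]
We use the norms
\begin{gather*}
|f|_\sigma=\|e^{\sigma\xi}f\|_{L^2},\qquad\|f\|_X=|f_\theta|_\sigma+\sum_{j\le2}|\nabla_\e^jf|_\sigma,\\
\|(P,v)\|_*=\|P\|_X+\|\nabla_\e P\|_X+\|v\|_X .
\end{gather*}
Let $\lambda_n=(\e^2n^2+ic_0n)^{1/2}$, with $\re\lambda_n\ge|\lambda_n|/\sqrt2$.

\begin{proposition}\label{wall}
There is a pair $(P,v)$ that satisfies \eqref{BC}, solves \eqref{BL} for $\xi\le2\ell^3$, and depends continuously on the data. It has the following properties.

\emph{(i)} We have $\|(P,v)\|_*\la\de_1^2$, and the norm of $(P,v)$ in $C^{4,1/2}\times C^{3,1/2}$ on $\xi\le2\ell^3$ is polynomially bounded.

\emph{(ii)} At $\xi=0$,
\[
|\bar v|+|\bar P_\xi|+\Big\|P+\sum_{0<\e|n|\le2\sigma}\frac{b_n}{\lambda_n}e^{in\theta}\Big\|_{H^1(\mathbb T)}\la\de_1^4 .
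\]

\emph{(iii)} We have $\sum|n||\varrho_n|\la\e\de^2$ and $\sum n^2|\varrho_n|=o(\de_2)$.
\end{proposition}

\begin{proof}
{\bf Step 1:} {\it The linear problem.}
Consider
\[
(c_0\p_\theta-\Delta_\e)v=N_1,\qquad(c_0\p_\theta-\Delta_\e)\Delta_\e P=N_2+\nabla_\e\cdot\mathbf N_3,
\]
with \eqref{BC} and with sources supported in $\xi\le4\ell^3$. We construct a solution, linear in the data, such that
\begin{equation}\label{lin}
\|(P,v)\|_*^2\la|(N_1,N_2,\mathbf N_3)|_\sigma^2+\sum_{n\ne0}|\lambda_n|^3\big(|w_n(1)|^2+|b_n|^2\big).
\end{equation}
Put $k=\e|n|$. Choose $\sigma_n\in\{\sigma,\sigma+\ell^{-3}\}$ with $|\sigma_n-k|\ge\ell^{-3}/2$. The weights $e^{\sigma_n\xi}$ and $e^{\sigma\xi}$ are comparable on the support of the sources. Extend $N_1,N_2,\mathbf N_3$ by zero to $\xi<0$, and solve by the Fourier transform in $\xi$ on the line $\zeta=\tau+i\sigma_n$. On this line
\[
1+\tau^2+k^2\la|\zeta^2+k^2|,\qquad1+\tau^2+|\lambda_n|^2\la|\zeta^2+\lambda_n^2| .
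\]
This particular solution therefore satisfies \eqref{lin}. For $n=0$ no boundary condition is required.

For $n\ne0$ we correct $v_n(0)$ by a multiple of $e^{-\lambda_n\xi}$. If $k\le2\sigma$, we correct $P_n'(0)$ by a multiple of $e^{-\lambda_n\xi}/\lambda_n$. If $k>2\sigma$, we correct $P_n'(0)$ and $P_n(0)$ by multiples of
\[
\mathsf e_1=\frac{e^{-k\xi}-e^{-\lambda_n\xi}}{\lambda_n-k},\qquad\mathsf e_0=e^{-k\xi}+k\mathsf e_1 .
\]
Up to powers of $\ell$, the first three correctors have norm at most $|\lambda_n|^{3/2}$, and $\mathsf e_0$ has norm at most $k^{1/2}|\lambda_n|^2$. These sizes match the trace inequalities
\[
|\lambda|^{3/2}|f(0)|\ls|\lambda|^2\|f\|_{L^2}+\|f''\|_{L^2},\qquad k^{1/2}|f(0)|\ls k\|f\|_{L^2}+\|f'\|_{L^2}.
\]
This proves \eqref{lin}.

Since $|\lambda_n|^3\ls|n|^{3/2}+\e^3|n|^3$, Proposition \ref{interior}(i) and \eqref{K1} show that the sum in \eqref{lin} is $O(\de_1^4)$.

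{\bf Step 2:} {\it The nonlinear problem.}
System \eqref{BL} has the form just considered. Here $N_1=-[R+P,v]-[P,w]$, and the source of the second equation is
\begin{multline*}
4\e\p_\xi\Delta_\e P+4\e^2\Delta_\e P-[R+P,\Delta_\e P]-2\e(R+P)_\theta\Delta_\e P\\
-\e r^2[P,Z-2w]-\e r^4\p_\theta(2wv+v^2-4\e P).
\end{multline*}
We multiply both sources by $\chi(\xi/(2\ell^3))$. If $\p_j$ denote the two components of $\nabla_\e$, then
\[
[R+P,\Delta_\e P]=\sum_j\big(\p_j[R+P,\p_jP]-[\p_jR,\p_jP]\big).
\]
The embedding $\|f\|+\sup_\theta\|f_\xi\|_{L^2_\xi}\ls\|f\|_X$ implies
\[
|[P,f]|_\sigma\ls\big(\|P\|_X+\|P_\xi\|_X\big)\|f\|_X .
\]
With \eqref{R} and Proposition \ref{interior}(i), we find that the linear terms in the sources have operator norm at most $\ell^C\de_1^2$. The bilinear terms have norm at most $\ell^C$.

By \eqref{lin} and the contraction principle there is a solution with $\|(P,v)\|_*\la\de_1^2$. It differs by at most $\ell^C\de_1^4$ from the solution without sources. The latter has zero mean, and $P_n(0)=-b_n/\lambda_n$ for $0<k\le2\sigma$. This proves (ii).

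The pair $(P,v)\in H^3\times H^2$ solves a semilinear elliptic system with principal parts $\Delta_\e^2$ and $\Delta_\e$. The traces of $P_\xi$ and $v$ are in $C^{3,1/2}$, and that of $P$ is a trigonometric polynomial of degree at most $2\sigma/\e$. Finitely many applications of the $L^p$ and Schauder estimates complete the proof of (i). Each costs a fixed power of $\de^{-1}$.

Finally, \eqref{K2} gives
\begin{equation}\label{b}
\|b-A\de^2\phi'(1)\cos\theta\|_{H^1(\mathbb T)}\ls\de_2 .
\end{equation}
By (ii), the bound $|\lambda_n|\gtrsim|n|^{1/2}$ and the Cauchy--Schwarz inequality,
\[
\sum|n||\varrho_n|\la\e\de^2+\e^{1/2}\de_1^4,\qquad\sum n^2|\varrho_n|\ls\e\de^2+\sigma\de_2+\ell^C\e^{-1/2}\de_1^4 .
\]
This proves (iii).
\end{proof}

Let $\chi_b=\chi(\xi/\ell^3)$. For a constant $Z_0$ fixed below, define on $B_1$
\[
\psi^t=\psi+\e\chi_bP,\qquad w^t=w+\chi_bv,\qquad Z^t=Z+Z_0+\Delta(\e\chi_bP)+2\chi_bv .
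\]
Let $\cL^t$ and $S^t$ be formed from $\psi^t$ and $w^t$. Then
\begin{equation}\label{tot}
\cL^tw^t=4\ka+f_1+g_1,\qquad\cL^tZ^t=-S^t_\theta+f_2+g_2 .
\end{equation}
The errors $g_1,g_2$ come from the cutoff and are supported in $\ell^3\le\xi\le2\ell^3$. There $e^{-\sigma\xi}\le e^{-\ell^2}$. They contain no derivatives of top order. By interpolation between the two bounds in Proposition \ref{wall}(i), $(g_1,g_2)$ is $O(\ka^n)$ in $C^{1,1/2}\times C^{1/2}$ for every $n$.

\subsection{The fixed point}

Let $\mathcal K$ be the set of all $(s_c,A,\psi^\flat,f_1,f_2)$ with $s_c\in I$ and $A\in[A_*/2,2A_*]$ that satisfy \eqref{K1}, \eqref{K2} and \eqref{K3}. It is nonempty, convex, and compact in $\mathbb R^2\times C^4\times C^1\times C^0$. We define the image of one of its points as follows.

Let $u_0$ be the sum of $\Delta^{-1}(Z-2w-q\psi)_{\neq}$ and the harmonic extension of $\varrho$. Let $(u_1,\mathbf a^\flat)$ be given by Proposition \ref{ray}(ii). Let the radial function $u_2$ and the constant $Z_0$ solve
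\begin{equation}\label{mean}
\Delta u_2=\overline{Z-2\tw}+Z_0,\qquad u_2(1)=0,\qquad\p_ru_2(1)=\big(\bar P_\xi-\bar v-\overline{\tw}\big)\big|_{r=1}.
\end{equation}
Put $\mathbf a=(a_1,a_2)=\mathbf a^\flat+(A\de^2\mathcal D,0)$, and
\[
\hat\psi^\flat=u_0+u_1+u_2,\qquad\hat f_i=\alpha^2\mathcal F_i(\psi^t,w^t)-g_i .
\]
Finally, let $\hat s_c$ be the point of $I$ nearest to $s_c+a_1$, and $\hat A$ the point of $[A_*/2,2A_*]$ nearest to $A+a_2$.

\begin{proposition}\label{fix}
There are $N_0$ and $N$ such that, for small $\ka$ and $0<\alpha\le\ka^N$, this map has a fixed point in $\mathcal K$.
\end{proposition}

\begin{proof}
By Propositions \ref{interior}(iii) and \ref{wall}(iii), $\|u_0\|+\|\p_\theta u_0\|\ls\de^{2.08}$. By Proposition \ref{ray}(ii),
\begin{equation}\label{ab}
\|\p_\theta u_1\|_{C^1}+|\mathbf a^\flat|\la\de^{2.08}.
\end{equation}
The same two propositions now give
\[
\|\nabla\hat\psi^\flat_\theta\|\la\de^{2-3\eta/2},\qquad\|\hat\psi^\flat_{\theta\theta}\|+\|\hat\psi^\flat_{r\theta}\|_{L^\infty(\p B_1)}=o(\de_2),\qquad\|\hat\psi^\flat_\theta\|_{L^\infty(\p B_1)}\la\de^5 .
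\]
By \eqref{tF}, Proposition \ref{interior}(i) and Proposition \ref{wall}(ii), $|\p_ru_2(1)|\ls\de_1^2$. We integrate \eqref{mean} over $B_1$ and over $B_r$, and use Proposition \ref{interior}(ii). This gives
\begin{equation}\label{Z0}
Z_0=-\frac{s_cJ_*\sqrt{A'}}{\pi}\,\de+o(\de),\qquad\|\hat\psi^\flat\|_{C^1}\ls\de .
\end{equation}
Next,
\begin{equation}\label{new}
\Delta\hat\psi^\flat=Z+Z_0-2\tw+q(\hat\psi^\flat-\psi)_{\neq}+\mathbf a^\flat\cdot x,\qquad\hat\psi^\flat|_{r=1}=\varrho .
\end{equation}
The term containing $q$ is $O(\de_1^2y_1^{-2})$ in $C^1$, and $\sum|n|^3|\varrho_n|\ls\de^{-1}$. So \eqref{CZ} and Proposition \ref{interior}(i) give
\[
\|\nabla^2\hat\psi^\flat\|\la\de^{1-\eta/2},\qquad\|\nabla^3\hat\psi^\flat\|\la\de^{-2-\eta}.
\]
Schauder estimates for \eqref{int} and \eqref{new} bound $\hat\psi^\flat$ in $C^{4,1/2}$ by a power of $\de^{-1}$. They use only the $C^3$ norm of $\psi$, so this power does not depend on $N_0$. We choose $N_0$ larger than it. For small $\de$, all the conditions in \eqref{K1} and \eqref{K2} then hold for $\hat\psi^\flat$.

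The pair $(\psi^t,w^t)$ is polynomially bounded in $C^{4,1/2}\times C^{3,1/2}$. Hence $(\mathcal F_1,\mathcal F_2)$ is polynomially bounded in $C^{1,1/2}\times C^{1/2}$. If $N$ is large, $(\hat f_1,\hat f_2)$ satisfies \eqref{K3}.

Thus the map sends $\mathcal K$ into itself. It is composed of uniquely solvable linear elliptic problems and a uniform contraction, each depending continuously on its data. Its values are bounded in the H\"older norms above, so by interpolation it is continuous on $\mathcal K$. Schauder's theorem applies.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}
Take a fixed point from Proposition \ref{fix}. By \eqref{tot}, the functions $(\psi^t,w^t,Z^t)$ solve the first two equations of \eqref{sys}, and $\alpha^2\mathcal F_i=O(\ka^{20})$. By \eqref{BC}, \eqref{mean} and the definition of $\varrho$, they satisfy the boundary conditions of \eqref{sys} with
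\[
c=-(\bar w+\bar v)|_{r=1}=c_0+O(\de_1^2).
\]
By \eqref{new} and the equation for $\Phi$,
\begin{equation}\label{last}
\Delta(\psi^t-\Psi)=\Theta+\mathbf a\cdot x,\qquad\Theta:=Z^t-2(w^t-W).
\end{equation}
It remains to show that $\mathbf a=0$.

{\bf Step 1:} {\it The speed.}
By \eqref{ab}, $a_1=\de^2(A\mathcal D+o(1))$. By Proposition \ref{ray}(i), this is positive if $s_c$ is the left endpoint of $I$, and negative if $s_c$ is the right endpoint. In both cases $\hat s_c\ne s_c$. So $s_c$ is an interior point and $a_1=0$. It follows that $\mathcal D=o(1)$, and hence $s_c\to s_*$ as $\ka\to0$.

{\bf Step 2:} {\it The torque identity.}
Multiply \eqref{last} by $\psi^t_\theta=-\frac12\{\psi^t,s\}$ and integrate over $B_1$. The left side vanishes, because $\psi^t$ is constant on the wall. Using the first two equations of \eqref{sys}, we get
\begin{align*}
a_2\int\psi^tx_1&=\frac12\int(s-1)\{\psi^t,Z^t-2w^t\}\\
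&=\frac\ka2\int(s-1)\Delta\Theta+O(\ka^{20})=\ka\Big(2\int_{B_1}\Theta-\int_{\p B_1}\Theta\Big)+O(\ka^{20}).
\end{align*}
The boundary conditions give $\int_{B_1}\Theta=2\pi(c-c_0)$ and $\bar\Theta(1)=\overline{Z^t}(1)+2(c-c_0)$. Also $\int\psi^tx_1=A\de^2(1+o(1))$. Therefore
\begin{equation}\label{torque}
a_2A\de^2(1+o(1))=-2\pi\ka\,\overline{Z^t}(1)+O(\ka^{20}).
\end{equation}

{\bf Step 3:} {\it The mean vorticity of the wall layer.}
Put $Q=R+P$. The mean of the second equation in \eqref{BL} is
\[
\bar\Xi_{\xi\xi}=\p_\xi\,\overline{Q_\theta\Xi+\e P_\theta Z}.
\]
We integrate twice from $\xi=\ell^3$, where the layer is smaller than every power of $\ka$. By \eqref{R} and Proposition \ref{wall}(i), the $L^2$ norms on $\xi\le\ell^3$ satisfy
\[
\|Q_\theta\|_{L^2}+\|P_\theta\|_{L^2}\la\de_1^2,\qquad\|\Xi-\Delta_\e Q\|_{L^2}\la\e .
\]
Note that $\ell^C\e\de_1^2=o(\de^4)$. Since $\overline{Q_\theta\Delta_\e Q}=\p_\xi\overline{Q_\theta Q_\xi}$, and $Q_\theta=0$ on the wall, we obtain
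\[
\bar\Xi(0)=-\int_0^{\ell^3}\overline{Q_\theta\Delta_\e Q}\,d\xi+o(\de^4)=-\overline{R_\theta R_\xi}\,\big|_{\xi=\ell^3}+o(\de^4).
\]
By \eqref{R}, $\p_\xi\overline{R_\theta R_\xi}=\overline{R_\theta\Delta_\e R}$ is at most $\ell^C\e\de_1^2$. So we may evaluate the last mean at $\xi=0$. There $R_\theta=-P_\theta$ and $(R_\xi)_{\neq}=-b$. By Proposition \ref{wall}(ii) and \eqref{b},
\[
\bar\Xi(0)=\sum_{0<\e|n|\le2\sigma}\re\Big(\frac{in}{\lambda_n}\Big)|b_n|^2+o(\de^4)=\frac{A^2\phi'(1)^2}{2\sqrt{2c_0}}\,\de^4+o(\de^4).
\]

{\bf Step 4:} {\it The amplitude.}
We combine Step 3 with Proposition \ref{interior}(ii), \eqref{Z0} and $s_c\to s_*$. With $\mathcal T$ as in \eqref{amp}, this gives
\[
\overline{Z^t}(1)=\bar Z(1)+Z_0+\bar\Xi(0)/\e=\de\big(\mathcal T(A)+o(1)\big).
\]
By \eqref{torque}, $a_2>0$ if $A=A_*/2$, and $a_2<0$ if $A=2A_*$. In both cases $\hat A\ne A$. Hence $a_2=0$. Then $\mathcal T(A)=o(1)$, and so $A\to A_*$.

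We have solved \eqref{sys}, and \eqref{vel} defines a solution of \eqref{NS}. It is smooth by elliptic regularity in the moving frame. In the laminar state $\nabla^\perp\Psi+Wx^\perp=0$. So the $L^\infty$ bound follows from \eqref{Z0}, \eqref{tF}, Proposition \ref{interior}(i) and Proposition \ref{wall}(i). Away from the wall $ru^r=-\alpha\psi_\theta$, and \eqref{K1} gives the formula for $u^r$. Lemma \ref{jump} gives the flux, with
\[
C_*=\tfrac12s_*j_*\big(A_*\phi_*(\sqrt{s_*})\big)^{1/2}>0 .\qedhere
\]
\end{proof}

\section{Appendix}

{\bf Appendix A: The helical reduction.}

Let $\mathbf k=\mathbf e_z+\alpha x^\perp$. In the frame moving with speed $c$, we look for a steady solution that is invariant under the screw motions generated by $\mathbf k$. On its cylindrical components $\p_z=-\alpha\p_\theta$, and $\mathbf k\cdot\nabla\mathbf u=\mathbf u\cdot\nabla\mathbf k$. On the section $z=0$ take
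\[
\mathbf u=\alpha V+w\mathbf k=\alpha U+w\mathbf e_z,\qquad V=\nabla^\perp\psi,\quad U=V+wx^\perp,\quad\mathsf p=\alpha^2\varpi .
\]
This field is divergence free. With $\p_\theta$ acting on polar components, put
\[
\mathbf M=V\cdot\nabla U+wU^\perp-\ka(\Delta+\alpha^2\p_\theta^2)U .
\]
For $\nu=\alpha\ka$, the horizontal and axial momentum equations are
\[
\mathbf M+\nabla\varpi=0,\qquad\cL w=4\ka+\alpha^2(\ka w_{\theta\theta}+\varpi_\theta).
\]
Since the disk is simply connected, they are equivalent to $\curl\mathbf M=0$ together with the first equation of \eqref{sys}, where
\[
\mathcal F_1=\ka w_{\theta\theta}-x^\perp\cdot\mathbf M .
\]
Expanding $U$, we find
\[
\mathbf M=V\cdot\nabla V+2wV^\perp-w^2x+(\cL w)x^\perp-\ka(\Delta V+2\nabla^\perp w)-\ka\alpha^2U_{\theta\theta}.
\]
Hence
\[
\curl\mathbf M=\cL(\Delta\psi+2w)+\p_\theta w^2+\dv(x\,\cL w)-\ka\alpha^2\p_\theta^2\curl U .
\]
Now substitute $\Delta\psi+2w=Z+2s$ and use $\cL(2s)=-4\psi_\theta-8\ka$. The condition $\curl\mathbf M=0$ becomes the second equation of \eqref{sys}, with
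\[
\mathcal F_2=\ka\,\p_\theta^2\curl U-\dv(x\mathcal F_1).
\]
In the moving frame the no-slip condition reads $U=0$ and $w=-c$ on $r=1$. This is the last line of \eqref{sys}.

\medskip
{\bf Appendix B: A barrier at the saddle.}

We prove \eqref{L0}. In the inner variables, with $\e=\de^3$,
\[
\de^{-1}\cL=2(H_Y\p_\theta-H_\theta\p_Y)-\e\big(4s\p_Y^2+4\de\p_Y+\de^2s^{-1}\p_\theta^2\big).
\]
Let $X=(X_1,X_2)=(\theta-\theta_\times,Y)$. We have $\nabla H=0$ at $X=0$. By \eqref{pend}, there is a fixed disk $|X|\le2\rho_0$ in which
\[
|\nabla_XH|\ls|X|,\qquad2(H_Y\p_\theta-H_\theta\p_Y)(X_1X_2)\ge c_1|X|^2,
\]
with $c_1>0$. Put
\[
\Lambda_1=\operatorname{arsinh}\frac{X_1X_2}{k\e},\qquad\rho=(X_1^2X_2^2+k^2\e^2)^{1/2}.
\]
If the constant $k$ is large, then in this disk
\[
\de^{-1}\cL\Lambda_1\ge\frac{c_1|X|^2-C\e\de}{\rho}-\frac{C\e|X|^2}{\rho^2}\ge c_2\min(1,|X|^2/\e)-C\de .
\]
Next let $\Lambda_2=\zeta(X/\sqrt\e)$, where $\zeta\in C_c^\infty(\mathbb R^2)$ equals $-X_2^2$ near the origin. Then
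\[
\de^{-1}\cL\Lambda_2\ge c_3-C\min(1,|X|^2/\e).
\]
Here $c_2,c_3>0$. A fixed positive combination of $\Lambda_1$ and $\Lambda_2$ is therefore $O(\ell)$, and $\cL$ applied to it is at least $2\de$ in the disk. Let $\Lambda_0$ be this combination multiplied by $\chi(|X|/\rho_0)$. Since $|\nabla_X\Lambda_1|\ls1/\e$, the cutoff changes $\cL\Lambda_0$ by $O(\ell\de)$. This proves \eqref{L0}, with $\mathcal N=\{|X|<\rho_0\}$.

\begin{thebibliography}{99}

\bibitem{B} G.K. Batchelor, On steady laminar flow with closed streamlines at large Reynolds number, J. Fluid Mech. 1 (1956), 177--190.

\bibitem{Ba} F. Baudoin, Bakry--\'Emery meet Villani, J. Funct. Anal. 273 (2017), 2275--2291.

\bibitem{BB} D.J. Benney and R.F. Bergeron, A new class of nonlinear waves in parallel flows, Stud. Appl. Math. 48 (1969), 181--204.

\bibitem{CWZ} Q. Chen, D. Wei and Z. Zhang, Linear stability of pipe Poiseuille flow at high Reynolds number regime, Comm. Pure Appl. Math. 76 (2023).

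\bibitem{CFLZ} Z. Chen, M. Fei, Z. Lin and J. Zhao, Prandtl--Batchelor flows with a point vortex on a disk, arXiv:2410.07759.

\bibitem{Da} R.E. Davis, On the high Reynolds number flow over a wavy boundary, J. Fluid Mech. 36 (1969), 337--346.

\bibitem{DW} K. Deguchi and A.G. Walton, A swirling spiral wave solution in pipe flow, J. Fluid Mech. 737 (2013), R2.

\bibitem{DIN} T.D. Drivas, S. Iyer and T.T. Nguyen, The Feynman--Lagerstrom criterion for boundary layers, arXiv:2308.15447.

\bibitem{FE} H. Faisst and B. Eckhardt, Traveling waves in pipe flow, Phys. Rev. Lett. 91 (2003), 224502.

\bibitem{FGLT} M. Fei, C. Gao, Z. Lin and T. Tao, Prandtl--Batchelor flows on a disk, arXiv:2111.03996.

\bibitem{FGLT2} M. Fei, C. Gao, Z. Lin and T. Tao, Prandtl--Batchelor flows on an annulus, arXiv:2111.07114.

\bibitem{FW} M.I. Freidlin and A.D. Wentzell, Random perturbations of Hamiltonian systems, Mem. Amer. Math. Soc. 109 (1994), no. 523.

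\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988), 110--125.

\bibitem{GXX} C. Gui, C. Xie and H. Xu, A selection principle for 2D steady Euler flows via the vanishing viscosity limit, arXiv:2601.08647.

\bibitem{Ha} R. Haberman, Critical layers in parallel flows, Stud. Appl. Math. 51 (1972), 139--161.

\bibitem{He} F. H\'erau, Short and long time behavior of the Fokker--Planck equation in a confining potential and applications, J. Funct. Anal. 244 (2007), 95--118.

\bibitem{JT} Z. Jia and T. Tao, Prandtl Batchelor flow in a periodic channel with counter moving walls, arXiv:2611.34443.

\bibitem{JS} D.D. Joseph and D.H. Sattinger, Bifurcating time periodic solutions and their stability, Arch. Rational Mech. Anal. 45 (1972), 79--109.

\bibitem{LZ} Z. Lin and C. Zeng, Inviscid dynamical structures near Couette flow, Arch. Ration. Mech. Anal. 200 (2011), 1075--1097.

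\bibitem{NPR} A. Novikov, G. Papanicolaou and L. Ryzhik, Boundary layers for cellular flows at high P\'eclet numbers, Comm. Pure Appl. Math. 58 (2005), 867--922.

\bibitem{R} O. Reynolds, An experimental investigation of the circumstances which determine whether the motion of water shall be direct or sinuous, and of the law of resistance in parallel channels, Phil. Trans. R. Soc. 174 (1883), 935--982.

\bibitem{SB} F.T. Smith and R.J. Bodonyi, Amplitude-dependent neutral modes in the Hagen--Poiseuille flow through a circular pipe, Proc. R. Soc. Lond. A 384 (1982), 463--489.

\bibitem{WX} Y. Wang and C. Xie, Uniform structural stability of Hagen--Poiseuille flows in a pipe, Comm. Math. Phys. 393 (2022).

\bibitem{WK} H. Wedin and R.R. Kerswell, Exact coherent structures in pipe flow: travelling wave solutions, J. Fluid Mech. 508 (2004), 333--371.

\bibitem{W} W.W. Wood, Boundary layers whose streamlines are closed, J. Fluid Mech. 2 (1957), 77--87.

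\end{thebibliography}
\end{document}
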